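# Estimation of a log-concave density in high dimension: Metric entropy and dimension-free rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the difficulty of estimating a log-concave density on $\mathbb R^d$ depends on $d$. We construct a log-concave estimator whose $L_1$ risk is at most $Cn^{-2/(d+k)}$ for all $n$ and $d$, where $C$ and $k$ are absolute constants. Combined with a known lower bound, this shows that the minimax risks for $L_1$ and squared Hellinger loss are of order $n^{-2/d}$, uniformly in $d\ge2$ and $n\le \exp(d^2)$. In particular, $2^{\Theta(d)}$ observations are necessary and sufficient to estimate a log-concave density, or a convex body, to a small fixed accuracy. The maximum likelihood estimator needs superexponentially many. The proof describes a density by optimal transport potentials, which are smooth even when the density is not.

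*Keywords:* convex body; metric entropy; minimax risk; optimal transport; sample complexity; shape constraints

## 1. Introduction

Qualitative constraints can replace the smoothness assumptions of classical density estimation. Log-concavity is an attractive constraint because it makes sense in every dimension and does not refer to a coordinate system. It requires that

$$f=\exp(-V)$$

for a convex function $V:\mathbb R^d\to(-\infty,\infty]$. Gaussian densities and uniform densities on convex bodies are examples.

For $d=1$, Dümbgen and Rufibach (2009) characterized the maximum likelihood estimator (MLE) and obtained its first rates of convergence. Cule *et al.* (2010) developed the multivariate MLE, and its rates in a fixed dimension are now well understood. For $d\ge2$, the minimax risk in squared Hellinger distance is of order $n^{-2/(d+1)}$ up to logarithmic factors, and the MLE attains this order (Kim and Samworth (2016), Kur *et al.* (2019)). For $L_1$ loss, the minimax rate is $n^{-2/(d+4)}$ (Kur *et al.* (2019)). Samworth (2025) gives a survey.

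These results contain constants that depend on $d$, and in high dimension the constants are decisive. A risk bound $C_dn^{-2/d}$ says nothing until $n$ exceeds $C_d^{d/2}$. Thus, to ask whether $C_d$ stays bounded is to ask whether exponentially many observations suffice.

Goyal and Rademacher (2009) proved that estimating a convex body from uniform samples requires $2^{\Omega(\sqrt d)}$ observations, and Kur *et al.* (2019) raised this to $2^{\Omega(d)}$. Upper bounds were given by Diakonikolas *et al.* (2017), Carpenter *et al.* (2018) and Kur *et al.* (2019). They all require $d^{\Omega(d)}$ observations, for a geometric reason. Dilating a convex body by $1+1/d$ changes its volume by a constant factor. An approximation from inside or outside must therefore have relative precision $1/d$, and a polytope approximating a ball that well needs roughly $d^{d/2}$ faces.

The present paper closes the gap: $2^{O(d)}$ observations suffice, and the dependence on the accuracy $\epsilon$ is $\epsilon^{-d/2}$, up to a fixed power of $\epsilon$. We cut the density into strongly log-concave pieces and describe each piece by the potential of the optimal transport map from a suitable reference measure. The main new tool is a stability inequality which says that knowing this potential to within $\epsilon/d$, in probability, determines the piece to within $\epsilon$. The potential has three derivatives in $L_2$, and this is exactly enough to reach that precision with $C^d\epsilon^{-d/2-O(1)}$ coefficients.

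Several ingredients are due to others. We use Caffarelli's (2000) contraction theorem and the solution of the slicing problem by Klartag and Lehec (2025). Third-derivative estimates for transport potentials are due to Kolesnikov (2013); we derive the version we need from McCann's (1997) proof of the Prékopa–Leindler inequality. Our count of coefficients follows Landau (1967). The choice of reference measure was suggested by the moment measures of Cordero-Erausquin and Klartag (2015).

Section 2 states the risk bounds. Section 3 presents the entropy bound behind them and the two properties of transport potentials on which it rests. Open questions are listed in Section 4, and the proofs are in the Appendix.

## 2. The minimax risk

Let $\mathcal F_d$ be the set of upper semicontinuous log-concave probability densities on $\mathbb R^d$. For non-negative integrable functions, put

$$H^2(f,g):=\int(\sqrt f-\sqrt g)^2\le\|f-g\|_1 .$$

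We write $|\cdot|$ for the Euclidean norm of a vector, matrix or higher-order array. Unless stated otherwise, $c$ and $C$ are positive absolute constants whose values may change from line to line. Estimators are based on $n$ independent observations.

*The upper bound.* Our main result allows the model to be misspecified.

**Theorem 2.1.** *There are absolute constants $C,k$ with the following property. Let $d,n\ge1$, and let $\mathcal F\subset\mathcal F_d$ be non-empty and invariant under invertible affine transformations. Then there is an estimator $\tilde f_n$ with values in $\mathcal F$ such that, for every probability density $p$ on $\mathbb R^d$,*

$$\mathbb E_p\|\tilde f_n-p\|_1\le3\inf_{f\in\mathcal F}\|f-p\|_1+Cn^{-2/(d+k)}.$$

*Optimality.* Let $u_K$ denote the uniform density on a convex body $K$. The following lower bound is due to Kur *et al.* (2019). We include a short proof for completeness.

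**Proposition 2.2.** *For $d\ge2$ and $n\ge1$, every estimator $\hat f$ satisfies*

$$\sup_K\mathbb E_{u_K}H^2(\hat f,u_K)\ge c\,n^{-2/(d+1)}.$$

If $n\le\exp(d^2)$, then $n^{-2/(d+k)}\le e^{2k}n^{-2/d}$. The two bounds therefore combine as follows.

**Corollary 2.3.** *Let $d\ge2$, and let $\mathcal R(n,d)$ be the minimax risk over $\mathcal F_d$ for either $L_1$ or squared Hellinger loss. Then*

$$c\,n^{-2/d}\le\mathcal R(n,d)\le C\,n^{-2/d}\qquad\text{for }1\le n\le\exp(d^2).$$

*For every $\epsilon\in(0,1)$, the smallest $n$ with $\mathcal R(n,d)\le\epsilon$ lies between $(c/\epsilon)^{(d+1)/2}$ and $(C/\epsilon)^{(d+k)/2}$.*

*Convex bodies.* Take $\mathcal F$ to be the set of all $u_K$. Since $\mathrm{vol}(K\triangle K')/\mathrm{vol}(K\cup K')\le\|u_K-u_{K'}\|_1$, we obtain a geometric version.

**Corollary 2.4.** *From $n\ge(C/\epsilon)^{(d+k)/2}$ uniform random points in an arbitrary convex body $K\subset\mathbb R^d$, one can construct a convex body $\tilde K$ with*

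$$\mathbb E\,\frac{\mathrm{vol}(K\triangle\tilde K)}{\mathrm{vol}(K\cup\tilde K)}\le\epsilon .$$

*Comparison with maximum likelihood.* A standard argument shows that the MLE cannot satisfy Theorem 2.1. The MLE vanishes outside the convex hull of the sample. Let the sample be uniform on the unit ball and let $1-1/d\le|x|\le1$. The point $x$ lies in the hull only if some observation falls in the cap $\{z:\langle z,x\rangle\ge|x|^2\}$, which is contained in a ball of radius $(2/d)^{1/2}$. Such points $x$ carry mass at least $1-e^{-1}$. Hence the squared Hellinger risk of the MLE exceeds $0.3$ whenever $n\le(d/2)^{d/2}/2$.

## 3. Metric entropy and transport potentials

For $b\ge1$, let

$$\mathcal F_d(b):=\Bigl\{f\in\mathcal F_d:\int|x|^2f(x)\,dx\le bd,\ \sup f\le b^d\Bigr\}.$$

For a suitable absolute constant $b$, this class contains an affine image of every log-concave density.

**Theorem 3.1.** *There is an absolute constant $k_o$ such that, for all $d\ge1$ and $\epsilon\in(0,1)$, the class $\mathcal F_d(b)$ can be partitioned into at most*

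$$\exp\bigl(C_b^{\,d}\,\epsilon^{-d/2-k_o}\bigr)$$

*sets of $L_1$-diameter at most $\epsilon$. Here, $C_b$ depends only on $b$.*

*Strongly log-concave pieces.* Put $Q:=[-\pi/2,\pi/2]^d$ and $R:=\pi\sqrt d/2$, so that $|x|\le R$ on $Q$. Let $\mathcal G$ consist of all $g=e^{-V}\in\mathcal F_d$ that vanish outside $Q$ and for which $V(x)-|x|^2/2$ is convex. A partition of unity will reduce Theorem 3.1 to this class.

For a convex body $A=-A\subset Q$, let

$$\mathcal G(A):=\{e^{-V}\in\mathcal G: V\le\min V+3d\text{ on some translate of }A\}.$$

The body $A$ records the shape of a density only coarsely.

*The reference measure.* Given $A$, define

$$\psi(y):=\max_{z\in A}\bigl(\langle z,y\rangle-|z|^2/2\bigr)=\bigl(|y|^2-\operatorname{dist}(y,A)^2\bigr)/2,$$

and let $\nu$ be the probability measure with density proportional to $e^{-\psi}$. We denote its density by $\nu(y)$. The gradient of $\psi$ is the metric projection onto $A$. Thus,

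$$\nabla\psi(y)\in A\ \text{ for all }y,\qquad |y|^2/2-\psi(y)\ \text{ is convex}.\tag{1}$$

By Caffarelli's theorem, each $g\in\mathcal G$ is the image of $\nu$ under a 1-Lipschitz map $T=\nabla\Phi$, where $\Phi$ is convex and $\Phi(0)=0$. We call $\Phi$ the *potential* of $g$. The first property in (1) yields the stability inequality.

**Theorem 3.2.** *Let $g_1,g_2\in\mathcal G(A)$ have potentials $\Phi_1,\Phi_2$. For $0<\epsilon\le1/10$,*

$$H^2(g_1,g_2)\le C\epsilon+12\,\nu\bigl(|\Phi_1-\Phi_2|\ge\epsilon/d\bigr).$$

The second property in (1) yields smoothness.

**Lemma 3.3.** *The potential of any $g\in\mathcal G$ has weak third derivatives, and*

$$\int|D^3\Phi|^2\,d\nu\le d .$$

The following calculation, made precise in Section A.3, shows how these results fit together. By Lemma 3.3, discarding the frequencies of $\Phi$ above $\rho$ should cause an error of order $\sqrt d\,\rho^{-3}$. For $\rho=(d/\epsilon)^{1/2}$, this equals $\epsilon^{3/2}/d$, which makes the bound of Theorem 3.2 of order $\epsilon$. Moreover, a ball of radius $\rho$ has volume at most $(2\pi e/\epsilon)^{d/2}$. All powers of $d$ have cancelled.

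## 4. Outlook

Our estimator selects from a net of doubly exponential size, so Theorem 2.1 concerns sample size only. We do not know whether its accuracy can be achieved in time $2^{O(d)}$.

We have not optimized $k$. For $\log n\gg d^2$, Theorem 2.1 does not recover the exact fixed-dimensional exponents $2/(d+1)$ and $2/(d+4)$. Whether those rates hold with absolute constants for all $n$ and all large $d$ is left open.

## Appendix: Auxiliary results and proofs

### A.1. Known results and elementary bounds

We use four results from the literature.

**(F1)** Let $\nu$ have a positive density proportional to $e^{-\psi}$ and a finite second moment, with $|y|^2/2-\psi(y)$ convex. Let $g=e^{-V}$ be a compactly supported density with $V(x)-|x|^2/2$ convex. Then $g$ is the image of $\nu$ under a 1-Lipschitz gradient $T$ of a convex function (Caffarelli (2000); see Fathi *et al.* (2020) for this generality). Moreover, $g(T(y))\det DT(y)=\nu(y)$ for almost every $y$ (McCann (1997)).

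**(F2)** Let $f\in\mathcal F_d$ be isotropic, that is, have mean zero and identity covariance. Then $\sup f\le C^d$ (Klartag and Lehec (2025)), and its marginal density in any direction is at most $1$ (Lovász and Vempala (2007)).

**(F3)** A convex body $A=-A$ with polar $A^\circ$ satisfies $d!\,\mathrm{vol}(A)\,\mathrm{vol}(A^\circ)\le C^d$. This follows from the Blaschke–Santaló inequality (Schneider (2014)).

**(F4)** Given densities $f_1,\dots,f_N$ and $m$ observations from any density $p$, one can select $\hat f\in\{f_1,\dots,f_N\}$ such that

$$\mathbb E\|\hat f-p\|_1\le3\min_j\|f_j-p\|_1+C\sqrt{\log(2N)/m}$$

(Yatracos (1985); Devroye and Lugosi (2001), Chapters 6 and 7).

Below, polynomial factors in $d$ are absorbed into $C^d$ without comment.

**Lemma A.1.** *Let $q=e^{-V}\in\mathcal F_d$. The set $\{V\le\min V+3d\}$ has probability at least $1/2$ under $q$. If $\int|x|^2q\le bd$ with $b\ge1$, then $\int\sqrt q\le(Cb)^d$.*

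**Proof.** If $m$ is a mode of $q$, then $\sqrt{q(x)q(m)}\le q((x+m)/2)$. Hence

$$\int\sqrt{q\,\sup q}\le2^d .$$

Outside the stated set, $q\le e^{-3d/2}\sqrt{q\sup q}$, so the mass there is at most $(2e^{-3/2})^d<1/2$.

Under the moment condition, at least half of the mass lies in the ball of radius $\sqrt{2bd}$, whose volume is at most $(Cb)^{d/2}$. Thus $\sup q\ge(Cb)^{-d/2}/2$, which gives the second claim. □

### A.2. Proofs of stability and smoothness

**Proof of Theorem 3.2.** Write $g_i=e^{-V_i}$, $T_i=\nabla\Phi_i$, $w:=\Phi_2-\Phi_1$, $a:=\epsilon/d$ and $E:=\{|w|<a\}$. Let $\|\cdot\|_A$ be the norm with unit ball $A$.

*Step 1: Lipschitz minorants.* Define

$$W_i(x):=\inf_z\bigl\{V_i(x-z)+(\|z\|_A/a-2)_+\bigr\},\qquad G_i:=e^{-W_i}.$$

The function $W_i$ is finite, convex and $a^{-1}$-Lipschitz with respect to $\|\cdot\|_A$. It satisfies

$$W_i(x+z)\le V_i(x)\qquad\text{whenever }\|z\|_A\le2a.\tag{A.1}$$

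In particular, $G_i\ge g_i$.

Choose $x_i$ such that $V_i\le\min V_i+3d$ on $x_i+A$. For $z\in A$ and $s>0$, convexity gives

$$V_i\Bigl(\frac{x+sx_i}{1+s}\Bigr)\le\frac{V_i(x-sz)+sV_i(x_i+z)}{1+s}\le V_i(x-sz)+3ds .$$

Consequently,

$$\int\sup_{\|z\|_A\le s}g_i(x-z)\,dx\le(1+s)^de^{3ds}\le e^{4ds}.$$

Since

$$G_i(x)\le\int_0^\infty e^{-r}\sup_{\|z\|_A\le a(2+r)}g_i(x-z)\,dr,$$

we obtain

$$\int G_i\le\frac{e^{8\epsilon}}{1-4\epsilon}=:1+\delta,\qquad\delta\le C\epsilon.\tag{A.2}$$

*Step 2: Integration by parts.* Let $W$ be the convolution of $W_1$ with a smooth, compactly supported probability density, and put $\xi:=(\nabla W)\circ T_2$. This vector field is bounded and Lipschitz. Almost everywhere,

$$\operatorname{div}\xi=\operatorname{tr}\bigl(D^2W(T_2)\,D^2\Phi_2\bigr)\ge0,$$

because both matrices are positive semidefinite. Since $W$ inherits the Lipschitz bound of $W_1$ and $\nabla\psi\in A$, we also have $\langle\xi,\nabla\psi\rangle\le1/a$.

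Let $\beta:=\min\{(w+a)_+,2a\}$. This function is bounded, non-negative and Lipschitz, with $\nabla\beta=1_E(T_2-T_1)$ almost everywhere. The vector field $\beta\xi e^{-\psi}$ and its first derivatives are integrable, so its divergence integrates to zero. This yields

$$\int\langle\xi,\nabla\beta-\beta\nabla\psi\rangle\,d\nu=-\int\beta\operatorname{div}\xi\,d\nu\le0 .$$

As $\beta=0$ on $\{w\le-a\}$ and $\beta=2a$ on $\{w\ge a\}$, it follows that

$$\int_E\langle\xi,T_2-T_1-\beta\nabla\psi\rangle\,d\nu\le2a\int_{\{w\ge a\}}\langle\xi,\nabla\psi\rangle\,d\nu\le2\nu(w\ge a).$$

By convexity, the integrand on the left is at least $W(T_2)-W(T_1+\beta\nabla\psi)$. Let the mollifier shrink, so that $W\to W_1$ uniformly. Since $\|\beta\nabla\psi\|_A\le2a$, inequality (A.1) gives

$$\int_E\bigl(W_1(T_2)-V_1(T_1)\bigr)\,d\nu\le2\nu(w\ge a).$$

Now interchange the two indices and add the resulting inequalities. All terms are integrable because log-concave densities have finite entropy. We obtain

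$$\int_E(W_1-V_2)(T_2)\,d\nu+\int_E(W_2-V_1)(T_1)\,d\nu\le2\nu(E^c).\tag{A.3}$$

*Step 3: Hellinger distance.* Use $t\ge2-2e^{-t/2}$, the fact that $T_2$ maps $\nu$ to $g_2$, and (A.2). The first integral in (A.3) is then at least

$$2\nu(E)-2\int\sqrt{G_1g_2}\ \ge\ H^2(G_1,g_2)-\delta-2\nu(E^c).$$

In the same way, the second is at least $-\delta-2\nu(E^c)$. Hence $H^2(G_1,g_2)\le2\delta+6\nu(E^c)$. Also, $H^2(g_1,G_1)\le\int(G_1-g_1)\le\delta$. The triangle inequality for $H$ now gives

$$H^2(g_1,g_2)\le6\delta+12\nu(E^c).\qquad\square$$

**Proof of Lemma 3.3.** Fix $z\in\mathbb R^d$ and put

$$S(y):=\frac{T(y+z)+T(y-z)}2,\qquad\Delta(y):=DT(y+z)-DT(y-z).$$

By (F1), $0\prec DT\preceq I$ almost everywhere. On the set of such matrices $P$, the second derivative of $-\log\det$ in a symmetric direction $B$ is $\operatorname{tr}(P^{-1}BP^{-1}B)\ge|B|^2$. Thus, almost everywhere,

$$\det DS(y)\ge\sqrt{\det DT(y+z)\det DT(y-z)}\;e^{|\Delta(y)|^2/8}.$$

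Log-concavity of $g$, the identity in (F1) and the second property in (1) give

$$g(S(y))\det DS(y)\ge\sqrt{\nu(y+z)\nu(y-z)}\;e^{|\Delta(y)|^2/8}\ge\nu(y)\,e^{-|z|^2/2+|\Delta(y)|^2/8}.$$

The Lipschitz map $S$ is the gradient of a convex function, so its fibres are convex. It is therefore injective on the set where $DS$ exists and is non-singular. By the area formula, the left-hand side integrates to at most one. Hence

$$\int e^{|\Delta|^2/8}\,d\nu\le e^{|z|^2/2},$$

and Jensen's inequality gives $\int|\Delta|^2d\nu\le4|z|^2$.

Take $z=se_i$, where $e_i$ is a coordinate vector, and let $s\downarrow0$. The quotients $\Delta/(2s)$ lie in the unit ball of $L_2(\nu)$ and converge to $\partial_iD^2\Phi$ as distributions. By weak compactness, $\int|\partial_iD^2\Phi|^2d\nu\le1$. Summing over $i$ completes the proof. □

### A.3. Proof of the entropy bound

We need two more lemmas, whose proofs follow the main argument. The first says that few reference measures are required.

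**Lemma A.2.** *For $M\ge2$, there is a family $\mathcal A_M$ of at most $\exp(C^d\log M)$ convex bodies $A=-A\subset Q$, each with volume and inradius at least $C^{-d}/M$, such that every $g\in\mathcal G$ with $\sup g\le M$ belongs to $\mathcal G(A)$ for some $A\in\mathcal A_M$.*

The second is a Poincaré inequality with a finite-dimensional correction. From now on, $\|\cdot\|$ is the norm of $L_2(\nu)$.

**Lemma A.3.** *Let $\Omega\subset\mathbb R^d$ have finite volume and let $0<\epsilon\le1/10$. There is an orthogonal projection $\Pi$ in $L_2(\nu)$ of rank at most $C^d\,\mathrm{vol}(\Omega)\,\epsilon^{-d/2}$ such that*

$$\|u\|\le2\sqrt{\epsilon/d}\,\|\nabla u\|+2\|\Pi u\|+2\|1_{\Omega^c}u\|$$

*whenever $u$ and its weak gradient belong to $L_2(\nu)$.*

We first treat the strongly log-concave pieces.

**Lemma A.4.** *For $M\ge2$ and $0<\epsilon\le1/10$, the class $\{g\in\mathcal G:\sup g\le M\}$ can be partitioned into $N$ sets, within each of which $H^2\le C\epsilon$, where*

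$$\log N\le C^d(M/\epsilon)^C\epsilon^{-d/2}.$$

**Proof.** By Lemma A.2, it suffices to partition $\mathcal G(A)$ for a fixed $A\in\mathcal A_M$. Let $s_A(y):=\max_{z\in A}\langle z,y\rangle$. Since $s_A-R^2/2\le\psi\le s_A$,

$$\int e^{s_A/2}\,d\nu\le e^{R^2/2}\,\frac{\int e^{-s_A/2}}{\int e^{-s_A}}=2^de^{R^2/2}\le C^d .$$

Every potential satisfies $|\Phi(y)|\le R|y|$, $|\nabla\Phi|\le R$ and $|D^2\Phi|\le\sqrt d$. The bound on the inradius gives $|y|\le C^dM\,s_A(y)$. With $\Omega:=\{s_A\le t\}=tA^\circ$, we deduce that

$$\|D^j\Phi\|\le C^dM,\qquad\|1_{\Omega^c}D^j\Phi\|\le C^dMe^{-t/8}\qquad(j=0,1,2).$$

Put $\eta:=\epsilon^{3/2}/d$ and choose $t$ so that the last bound equals $\eta$. By (F3) and the inequality $t^d\le d!\,e^t$,

$$\mathrm{vol}(\Omega)\le e^t\,d!\,\mathrm{vol}(A^\circ)\le C^d(M/\epsilon)^C.$$

Let $\Pi$ be given by Lemma A.3, acting on arrays entrywise. The vectors $(\Pi\Phi,\Pi\nabla\Phi,\Pi D^2\Phi)$ lie in a ball of radius $C^dM$ in a Euclidean space of dimension at most $3d^2\operatorname{rank}\Pi$. Partition this ball into sets of diameter at most $\eta$. By the usual volume bound, this can be done with a number of sets whose logarithm is at most

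$$3d^2\operatorname{rank}(\Pi)\log(C^dM/\eta)\le C^d(M/\epsilon)^C\epsilon^{-d/2}.$$

Let $w$ be the difference of two potentials whose vectors lie in the same set. Apply Lemma A.3 successively to $w$, to the entries of $\nabla w$ and to the entries of $D^2w$. Since $2\sqrt{\epsilon/d}\le1$, and $\|D^3w\|\le2\sqrt d$ by Lemma 3.3,

$$\|w\|\le8(\epsilon/d)^{3/2}\|D^3w\|+2\sum_{j=0}^2\bigl(\|\Pi D^jw\|+\|1_{\Omega^c}D^jw\|\bigr)\le34\eta .$$

Chebyshev's inequality gives $\nu(|w|\ge\epsilon/d)\le34^2\epsilon$, and Theorem 3.2 completes the proof. □

**Proof of Theorem 3.1.** In this proof, the base $C$ in a factor $C^d$ may depend on $b$, while all exponents of $\epsilon$ are absolute. We may assume that $\epsilon\le1/10$. It suffices to obtain diameters $C\epsilon$, because rescaling $\epsilon$ only changes $C_b$.

*Step 1: A partition of unity.* Let $\chi(x):=1_Q(x)\prod_i\cos^2x_i$. The translates $\chi(\cdot-z)$, for $z\in(\pi/2)\mathbb Z^d$, sum to one. For $f\in\mathcal F_d(b)$, write

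$$f=\sum_zp_z\,g_z(\cdot-z),\qquad p_z:=\int f(x+z)\chi(x)\,dx,\qquad g_z:=f(\cdot+z)\chi/p_z,$$

omitting terms with $p_z=0$. Since $(-\log\cos^2)''\ge2$, each $g_z$ belongs to $\mathcal G$.

Let $X$ have density $f$, let $U$ be independent and uniform on $\frac32Q$, and let $q$ be the density of $X+U$. It is log-concave with second moment at most $Cbd$. For $y\in z+Q/2$,

$$p_z\le\mathbb P(X\in z+Q)\le\mathrm{vol}(\tfrac32Q)\,q(y).$$

The cubes $z+Q/2$ tile $\mathbb R^d$, so Lemma A.1 gives $\sum_z\sqrt{p_z}\le C^d$. Hence, for a suitable $M=C^d\epsilon^{-2}$, the set $I:=\{z:p_z\ge1/M\}$ satisfies

$$\sum_{z\notin I}p_z\le M^{-1/2}\sum_z\sqrt{p_z}\le\epsilon,\qquad\#I\le M .$$

For $z\in I$, we have $\sup g_z\le b^dM$ and, by Chebyshev's inequality, $|z|\le R+\sqrt{bdM}$.

*Step 2: Hellinger entropy.* Classify $f$ by the following data:

- the set $I$;
- the integers $\lfloor Mp_z/\epsilon\rfloor$, for $z\in I$;
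- for each $z\in I$, the set containing $g_z$ in the partition of Lemma A.4, applied with $b^dM$ in place of $M$.

The logarithm of the number of classes is at most $C^d\epsilon^{-d/2-k_1}$ for an absolute constant $k_1$.

The triangle inequality in $\ell_2$ shows that $H^2(\sum f_z,\sum f'_z)\le\sum H^2(f_z,f'_z)$ for non-negative functions. If $f$ and $f'$ are in the same class, it follows that

$$H^2(f,f')\le\sum_{z\notin I}(p_z+p'_z)+2\sum_{z\in I}\bigl(p_zH^2(g_z,g'_z)+|p_z-p'_z|\bigr)\le C\epsilon .$$

*Step 3: From $H^2$ to $L_1$.* For $f=e^{-V}\in\mathcal F_d(b)$, define a log-concave density on $\mathbb R^{d+1}$ by

$$f^*(x,s):=d\,e^{-sd}\,1\{sd\ge V(x)\}.$$

At each point, two such densities are either equal or one of them vanishes. Therefore

$$H^2(f_1^*,f_2^*)=\|f_1^*-f_2^*\|_1=\|f_1-f_2\|_1 .$$

The density $f^*$ is that of $(X,(V(X)+Z)/d)$, where $Z$ is an independent standard exponential variable. We have $V\ge-d\log b$, and $\mathbb Ee^{V(X)/2}=\int\sqrt f\le(Cb)^d$ by Lemma A.1. So the second moment of the last coordinate is bounded in terms of $b$. Moreover, $\sup f^*\le db^d$. Thus $f^*\in\mathcal F_{d+1}(b')$ for some $b'$ depending only on $b$. Step 2, applied in dimension $d+1$, proves the theorem with $k_o=k_1+1/2$. □

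**Proof of Lemma A.2.** Let $g=e^{-V}$ and $K:=\{V\le\min V+3d\}\subset Q$. By Lemma A.1, $\mathrm{vol}(K)\ge1/(2M)$. The sets $S_x:=(K-x)\cap(x-K)$ are symmetric and contained in $Q$, and

$$\int_K\mathrm{vol}(S_x)\,dx=2^{-d}\,\mathrm{vol}(K)^2.$$

So some $S=S_x$ has volume at least $2^{-d-1}/M$. If $r$ is its inradius, then $S$ lies in the intersection of a slab of width $2r$ with the ball of radius $R$, whence $\mathrm{vol}(S)\le rC^d$. Thus $r\ge r_o:=C^{-d}/M$.

Let $\Gamma:=(r_o/(4\sqrt d))\mathbb Z^d$. Choose a maximal subset $\mathcal N$ of $S\cap\Gamma$ that is $1/4$-separated in the norm $\|\cdot\|_S$. It has at most $9^d$ points.

For $y\in S$, some point of $\Gamma$ is within $\|\cdot\|_S$-distance $1/8$ of $7y/8$, and that point lies in $S$. Hence $y$ is within distance $1/2$ of $\mathcal N$. With $A:=\operatorname{conv}(\mathcal N\cup-\mathcal N)$, we get $S\subset A+S/2$. Comparing support functions gives $S/2\subset A\subset S$.

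So $g\in\mathcal G(A)$, and $A$ has the required volume and inradius. Finally, $A$ is determined by at most $9^d$ points of $\Gamma\cap Q$, a set of cardinality at most $(C^dM)^d$. □

**Proof of Lemma A.3.** The map $u\mapsto F:=u\sqrt{\nu(\cdot)}$ is unitary from $L_2(\nu)$ onto $L_2(\mathbb R^d)$. Since $|\nabla\psi|\le R$,

$$\|\nabla F\|_2\le\|\nabla u\|+(R/2)\|u\| .$$

Let $P$ be the Fourier projection onto the ball $B_\rho$ of radius $\rho:=\sqrt{d/\epsilon}$. As $R/(2\rho)=\pi\sqrt\epsilon/4\le1/4$, Plancherel's identity gives

$$\|F-PF\|_2\le\|\nabla u\|/\rho+\|u\|/4 .$$

The operator $P1_\Omega$ has squared Hilbert–Schmidt norm

$$N_o:=(2\pi)^{-d}\,\mathrm{vol}(\Omega)\,\mathrm{vol}(B_\rho)\le C^d\,\mathrm{vol}(\Omega)\,\epsilon^{-d/2}.$$

At most $16N_o$ of its singular values exceed $1/4$. Let $\Pi$ be the projection onto the corresponding right singular vectors, transferred to $L_2(\nu)$. Then

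$$\|PF\|_2\le\|\Pi u\|+\|u\|/4+\|1_{\Omega^c}u\|.$$

Adding the two bounds and subtracting $\|u\|/2$ proves the lemma. □

### A.4. Proofs of the risk bounds

**Proof of Theorem 2.1.** Let $b$ be a sufficiently large absolute constant and let $\epsilon\in(0,1)$. By Theorem 3.1, the class $\mathcal F\cap\mathcal F_d(b)$ contains an $\epsilon$-net $\mathcal N$ in $L_1$ with $\log\#\mathcal N\le C^d\epsilon^{-d/2-k_o}$. It remains to deal with the unknown affine position.

*The estimator.* Form $J:=\lfloor n/(2d+2)\rfloor$ disjoint blocks of $d+1$ observations. An affinely independent block $(Y_0,\dots,Y_d)$ defines coordinates

$$\lambda(x):=B^{-1}(x-Y_0),\qquad B:=(Y_1-Y_0,\dots,Y_d-Y_0).$$

Put $\tau:=(200d)^{-d-1}$, and let $\mathcal L$ be the set of invertible affine maps with all coefficients in $\tau\mathbb Z\cap[-9d,9d]$. Then $\log\#\mathcal L\le Cd^4$.

As candidates, take the images of all members of $\mathcal N$ under all maps $(\alpha\circ\lambda)^{-1}$, where $\alpha\in\mathcal L$ and $\lambda$ comes from a block. Add one fixed member of $\mathcal F$. Select $\tilde f_n$ among the candidates by (F4), using the remaining observations, of which there are at least $n/2$.

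*Its risk.* The claim is trivial if the infimum in the theorem is at least $2/3$. So fix $f\in\mathcal F$ with $\|f-p\|_1<2/3$. The value $\lambda(x)$ is unchanged when one affine transformation is applied to both $x$ and the block. We may therefore work in coordinates in which $f$ is isotropic.

Call a block *good* if $|Y_i|\le4\sqrt d$ for all $i$, and each $Y_i$ with $i\ge1$ has distance at least $1/24$ from the affine hull of its predecessors. Probabilities under $p$ and $f$ differ by less than $1/3$. By Chebyshev's inequality and (F2), each $Y_i$ violates these conditions with conditional probability at most $1/16+1/12+1/3<1/2$. Hence

$$\mathbb P(\text{no good block})\le(1-2^{-d-1})^J\le2^{d+1}/(J+1)\le C^d/n .$$

For a good block, $\|B\|_{\rm op}\le8d$ and $|\det B|\ge24^{-d}$, so $\|B^{-1}\|_{\rm op}\le(200d)^d$. Round the coefficients of $\lambda^{-1}(u)=Y_0+Bu$ to $\tau\mathbb Z$ to obtain a map $\alpha$. The linear part of $\alpha\circ\lambda$ is within $1/200$ of the identity in operator norm, so $\alpha\in\mathcal L$. Also, $|\alpha\circ\lambda(0)|\le\sqrt d$. By (F2), the image of $f$ under $\alpha\circ\lambda$ belongs to $\mathcal F\cap\mathcal F_d(b)$. Thus some candidate is within $\epsilon$ of $f$, and

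$$\mathbb E\|\tilde f_n-p\|_1\le3\|f-p\|_1+3\epsilon+C\sqrt{\frac{\log n+C^d\epsilon^{-d/2-k_o}}n}+2\min\Bigl(1,\frac{C^d}n\Bigr).$$

Put $k:=2k_o+4$ and $\epsilon:=C_1n^{-2/(d+k)}$ for a large absolute constant $C_1$. If $\epsilon\ge1$, the theorem is trivial. Otherwise,

$$C^d\epsilon^{-d/2-k_o}/n=C^dC_1^{-(d+k)/2}\epsilon^2\le\epsilon^2 .$$

Furthermore, $\sqrt{\log(n)/n}\le Cn^{-2/5}\le C\epsilon$ and $\min(1,C^d/n)\le(C^d/n)^{2/(d+k)}\le C\epsilon$. Taking the infimum over $f$ completes the proof. □

**Proof of Proposition 2.2.** Measure volumes relative to the unit ball $B_1$, whose Lebesgue measure we denote by $\kappa_d$. Choose $\alpha\in(0,\pi/2)$ so that the caps $\{x\in B_1:\langle x,\theta\rangle>\cos\alpha\}$, for $|\theta|=1$, have volume $v:=1/(8n)$. Let $\sigma$ be the fraction of the unit sphere contained in such a cap. Then $v\le\sigma$, and

$$v=\frac{\kappa_{d-1}}{\kappa_d}\int_0^\alpha\sin^dt\,dt,\qquad\sigma=\frac{(d-1)\kappa_{d-1}}{d\kappa_d}\int_0^\alpha\sin^{d-2}t\,dt .$$

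The first formula gives $v\le C\sqrt d\,\sin^{d+1}\alpha$. Since the sine is increasing and concave on $[0,\alpha]$,

$$\frac v\sigma\ge\frac1\alpha\int_0^\alpha\sin^2t\,dt\ge\frac{\sin^2\alpha}3\ge c\,n^{-2/(d+1)}.$$

Take $N:=\lceil1/(4\sigma)\rceil$ caps with independent uniform directions. Let $D_j$ be the part of the $j$th cap that lies in no other cap, and let $v_j$ be its volume. A given point lies in a random cap with probability at most $\sigma$. So there is a realization with

$$\sum_jv_j\ge Nv\bigl(1-(N-1)\sigma\bigr)\ge3v/(16\sigma).$$

For $\omega\in\{0,1\}^N$, let $K_\omega$ be the ball with the caps $\{j:\omega_j=1\}$ removed. This is a convex body of volume at least $1-Nv\ge1/2$.

Suppose that $\omega$ and $\omega'$ differ only in coordinate $j$. The laws of the two samples are then at total variation distance at most $2nv=1/4$. On $D_j$, one density vanishes and the other is at least $1/\kappa_d$. Hence, for any $\hat f\ge0$,

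$$\int_{D_j}\bigl(\hat f^{1/2}-u_{K_\omega}^{1/2}\bigr)^2+\int_{D_j}\bigl(\hat f^{1/2}-u_{K_{\omega'}}^{1/2}\bigr)^2\ge v_j/2 .$$

Integrate this against the minimum of the two sample laws, average over $\omega$, and sum over the disjoint sets $D_j$. The average risk is at least $(3/16)\sum_jv_j\ge c\,n^{-2/(d+1)}$. □
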